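\documentclass{amsart}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\bH}{\mathbf H}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fr}{\mathfrak r}
\newcommand{\sU}{\mathsf U}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title{The $\mu$-Invariants of Iwasawa's Non-Cyclotomic $\mathbb Z_p$-extensions over CM Fields}
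\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Iwasawa obtained positive $\mu$-invariants by composing an anticyclotomic $\mathbb Z_p$-extension of a CM field $k$ with a ramified extension $K/k$. We compute these invariants exactly for every CM field, every prime $p$, every cyclic $p$-extension $K/k$, and every anticyclotomic $\mathbb Z_p$-extension outside finitely many hyperplanes. For an arbitrary $p$-extension $K/k$, we determine when they vanish.
\end{abstract}
\maketitle

\section{Introduction}

Let $p$ be prime and let $k$ be a CM field of degree $2d$ with maximal real subfield $F$. A $\mathbb Z_p$-extension $k_\infty/k$ is \emph{anticyclotomic} if it is Galois over $F$ and complex conjugation acts on $\Gal(k_\infty/k)$ by $-1$. For a finite extension $K/k$, put $K_\infty=Kk_\infty$. The exponent of $p$ in the class number of the $n$th layer of $K_\infty/K$ is eventually $\mu p^n+\lambda n+\nu$.

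Call a prime $q\nmid p$ of $F$ \emph{nonsplit} if there is only one prime of $k$ above it. Iwasawa \cite{Iw} observed that nonsplit primes split completely in $k_\infty/k$. If $K/k$ is cyclic of degree $p$ and is ramified at $s$ nonsplit primes, his argument gives $\mu\ge s-d$. Hubbard and Washington \cite{HW} studied the case $d=1$. They showed by computation that $\mu=s-1$ in a number of examples with $p=2,3$, asked whether the bound is always sharp, and proposed a possible counterexample.

In the following, we determine $\mu$ for all $d$ and $p$. The anticyclotomic $\mathbb Z_p$-extensions of $k$ correspond to surjections $\rho:\Gamma\to\mathbb Z_p$, where $\Gamma\simeq\mathbb Z_p^d$. A statement holds for \emph{generic} $k_\infty$ if it holds for all $\rho$ outside finitely many hyperplanes $\rho(\gamma)=0$, $\gamma\ne1$. When $d=1$, nothing is excluded.

\begin{theorem}\label{Main}
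Let $K/k$ be cyclic of $p$-power degree. For $i,j\ge1$, let $s_{ij}$ be the number of nonsplit primes that have at least $i$ primes above them in $K$ and have ramification index at least $p^j$ in $K/k$. For generic $k_\infty$,
$$
\mu(K_\infty/K)=\sum_{i,j\ge1}\max(0,\,s_{ij}-d).
$$
If also $K\cap k_\infty=k$, the elementary $\Lambda$-module attached to the class groups of $K_\infty/K$ has exactly $\sum_i\max(0,s_{ij}-d)$ summands $\Lambda/(p^a)$ with $a\ge j$.
\end{theorem}

\begin{corollary}\label{Cor}
If $K/k$ is cyclic of degree $p$ and is ramified at exactly $s$ nonsplit primes, then $\mu=\max(0,s-d)$ for generic $k_\infty$.
\end{corollary}

\begin{theorem}\label{Vanish}
Let $K/k$ be any finite Galois $p$-extension, ramified at exactly $s$ nonsplit primes. For generic $k_\infty$, we have $\mu(K_\infty/K)=0$ if and only if $s\le d$.
\end{theorem}

There are no hypotheses on the class number of $k$ or on the decomposition of $p$, and $p=2$ is allowed. The word ``generic'' cannot be removed (Section \ref{SectEx}). We do not determine the exceptional hyperplanes, and we do not obtain the value of a positive $\mu$ when $K/k$ is not cyclic.

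Hajir and Maire \cite{HM} extended Iwasawa's lower bound to certain non-abelian towers. On the analytic side, Finis \cite{Fi}, Hida \cite{Hi3} and Hsieh \cite{Hs} computed $\mu$-invariants of anticyclotomic $p$-adic $L$-functions when the primes above $p$ split in $k/F$.

Our problem is to bound $\mu$ from above. Roughly, we must show that \emph{any} $d$ ramified nonsplit primes impose independent conditions on the units in Chevalley's formula. We do this with Heegner points on Shimura curves ramified at these primes, using an Eisenstein eigenform of $p$-adic weight $0$. The reciprocity law for these points is that of Bertolini and Darmon \cite{BD} (see \cite{Ne2} for totally real fields), and their use in Hida families goes back to Howard \cite{Ho}. The non-vanishing argument is due to Vatsal \cite{Va} and Cornut--Vatsal \cite{CV}. The eigenform is constructed by Ribet's method of raising the level \cite{Ri} (compare \cite{New}), together with an idea of Prasad and Rapinchuk \cite{PR}.

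\section{Preliminaries}

We use the following notation.
\begin{itemize}
\item $c$ is a complex conjugation, and $\chi^c(g)=\chi(cgc)$ for a character $\chi$ of $G_k$.
\item A \emph{split} prime is a prime $v\nmid p$ of $F$ that splits in $k$. A nonsplit prime is identified with the prime of $k$ above it.
\item A hat denotes finite adeles. We write $k_v=k\otimes_FF_v$, and $\fo_v$, $\fo_{k,v}$ for the maximal orders of $F_v$, $k_v$. A subscript $p$ denotes the product over $v\mid p$.
\item Galois characters are regarded as idele class characters, with a uniformizer $\varpi_v$ corresponding to the arithmetic Frobenius. $\cN$ is the $p$-adic cyclotomic character.
\item $E/\mathbb Q_p$ is a sufficiently large finite extension, with ring of integers $O$, uniformizer $\pi$, and residue field $\mathbb F$.
\item $X$ is the Galois group of the maximal unramified abelian pro-$p$ extension of $K_\infty$, and $\Lambda=\mathbb Z_p[[T]]$.
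\item $Z=\hat F^\times\prod_{v\text{ split}}\fo_{k,v}^\times\prod'_{v\text{ nonsplit}}k_v^\times\subset\hat k^\times$ and $\mathcal G=\hat k^\times/k^\times Z$. The torsion subgroup of $\mathcal G$ is $\Delta$, and $\Gamma=\mathcal G/\Delta$.
\end{itemize}

\begin{lemma}\label{LemmaSplit}
The group $\Delta$ is finite, and $\Gamma\simeq\mathbb Z_p^d$ is the Galois group of the composite of the anticyclotomic $\mathbb Z_p$-extensions. Nonsplit primes have trivial decomposition group in $\Gamma$. All other finite primes have infinite decomposition group.
\end{lemma}
\begin{proof}
In $\hat k^\times/\hat F^\times$, the image of $Z$ is compact and $k^\times/F^\times$ is discrete and cocompact. Therefore $\fo_{k,p}^\times/\fo_p^\times\to\mathcal G$ has finite kernel and cokernel. This gives the structure of $\mathcal G$ and the statement for primes above $p$. A $\mathbb Z_p$-valued idele class character is negated by $c$ exactly when it kills $\hat F^\times$, and it then kills $Z$. Finally, let $w$ lie above a split prime and suppose $\varpi_w^n\in\alpha Z$ with $\alpha\in k^\times$. The components at $p$ show that $\alpha\in F$. Comparing valuations at $w$ and $cw$ gives $n=0$.
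\end{proof}

\section{Selmer Groups}\label{SectSel}

Let $R$ be the localization of $O[[\Gamma]]$ at $(\pi)$. It is a discrete valuation ring, whose residue field we call $Q$. Let $G_k$ act on $O[[\Gamma]]$ through $G_k\to\Gamma$. For a finite $O[G_k]$-module $M$, put
$$
\bH(M)=\varinjlim_\Sigma H^1(G_{k,\Sigma},M\otimes O[[\Gamma]])\otimes R,\qquad
\bH_w(M)=H^1(k_w,M\otimes O[[\Gamma]])\otimes R,
$$
where $\Sigma$ runs through finite sets of primes. Lemma \ref{LemmaSplit} has three consequences. The functors $\bH$ and $\bH_w$ for $w\mid p$ are left exact, since the corresponding $H^0$ vanish. We have $\bH_w=0$ above split primes, by local duality and the Euler characteristic formula. Finally, $\bH_q(M)=H^1(k_q,M)\otimes R$ for nonsplit $q$.

Let $\cL$ be a collection of subspaces $L_q\subseteq H^1(k_q,\mathbb F_p)$, one for each nonsplit $q$, almost all equal to the unramified line. Recall that $H^1(k_q,\mathbb F_p)$ has dimension $2$ if $\zeta_p\in k_q$, and dimension $1$ otherwise. Define
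\begin{align*}
\Sel_\cL&=\{x\in\bH(\mathbb F): x_q\in L_q\otimes Q\text{ for all }q,\ x_w=0\text{ for all }w\mid p\},\\
\Sel_\cL^*&=\{y\in\bH(\mathbb F(1)): y_q\in L_q^\perp\otimes Q\text{ for all }q\}.
\end{align*}
Global duality (see \cite{Ne1}) gives the Greenberg--Wiles formula
\begin{equation}\label{GW}
\dim_Q\Sel_\cL-\dim_Q\Sel^*_\cL=-d+\sum_q(\dim L_q-1).
\end{equation}
Duality inverts the action of $\Gamma$, but the involution $\gamma\mapsto\gamma^{-1}$ of $O[[\Gamma]]$ shows that this does not change dimensions. The same involution, combined with $c$, gives a semilinear bijection $\Sel_\cL\to\Sel_{c\cL}$ compatible with localization.

\begin{theorem}\label{SelThm}
Suppose that no $L_q$ is zero and that exactly $n$ of them have dimension $2$. Then $\dim\Sel_\cL=\max(0,n-d)$.
\end{theorem}

The proof uses the following result, which is established in Sections \ref{SectIhara}--\ref{SectHeeg}.

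\begin{proposition}\label{PropHeeg}
Let $S$ be a set of $d$ nonsplit primes. Let $\chi:G_k\to O^\times$ be a character of finite order that is trivial on $G_{k_q}$ for $q\in S$ and whose restriction $\psi$ to $\hat F^\times$ is non-trivial. Let $S'$ be a finite set of nonsplit primes, disjoint from $S$, such that $\chi$ and $k/F$ are unramified at the nonsplit primes outside $S\cup S'$. Assume $O$ is large enough.

For every $C\ge0$ there are an integer $r\ge1$ and a finite Galois extension $F'/F$, containing $k(\zeta_{p^r})$ and the field cut out by $\chi$, with the following property. For almost every prime $\ell$ of $F$ whose Frobenius in $\Gal(F'/F)$ is conjugate to $c$, one of the following holds.
\begin{enumerate}
\item[(i)] For some $a\le r$ there is $z\in\bH((O/\pi^a)(\cN/\chi^c))$ with $\pi^Cz\ne0$ that is trivial at $\ell$ and above $p$, and unramified at the nonsplit primes outside $S\cup S'$.
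\item[(ii)] There is $z\in\bH((O/\pi^r)(\chi))$ with $\pi^Cz\ne0$ that is trivial at $S$ and unramified at the nonsplit primes outside $S'\cup\{\ell\}$. Moreover, every value of $z_\ell\in\Hom(G_{k_\ell},R/\pi^r)$ is a multiple of $z_\ell(\tau)$, where $\tau$ generates tame inertia.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{SelThm}]
We first need a supply of primes $\ell$.

\begin{lemma}\label{Cheb}
Let $x\in\bH(\mathbb F)$ and $y\in\bH(\mathbb F(1))$ be nonzero, and let $F'\supseteq k(\zeta_p)$ be finite and Galois over $F$. Infinitely many $\ell$ with Frobenius $c$ in $\Gal(F'/F)$ satisfy $x_\ell\ne0$ and $y_\ell\ne0$.
\end{lemma}
\begin{proof}
After scaling, represent $x$ and $y$ by cocycles with values in $\mathbb F[[\Gamma]]$. Let $N$ be the kernel of $G_{F'}\to\Gamma$. Some central element of $G_k/N$ acts on the coefficients as an element $\gamma\ne1$ of $\Gamma$, so $\gamma-1$ kills the kernel of restriction to $N$. Hence $x|_N$ is a nonzero homomorphism. Conjugation by an element of $G_{F'}$ with image $\gamma$ multiplies $x(g)$ by $\gamma$ and multiplies $x(cgc)$ by $\gamma^{-1}$. Therefore
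$$
g\mapsto x((cg)^2)=x(cgc)+x(g)
$$
is a nonzero homomorphism on $N$. The same holds for $y$. Since $N$ is not a union of two proper subgroups, both are nonzero at some $g$. Take $\ell$ with Frobenius sufficiently close to $cg$.
\end{proof}

It suffices to treat $n=d$. If $n<d$, we enlarge some of the $L_q$. If $n>d$, we shrink $n-d$ of them to lines, which can only enlarge $\Sel^*_\cL$, and use (\ref{GW}).

So let $n=d$, and suppose that $\Sel_\cL$ and $\Sel_\cL^*$ have common dimension $m\ge1$. Take nonzero elements $x,y$ in them, and a prime $\ell$ as in Lemma \ref{Cheb} with $L_\ell$ unramified. By (\ref{GW}),
\begin{equation}\label{relax}
\text{dropping the condition at $\ell$ changes neither $\Sel_\cL$ nor $\Sel^*_\cL$.}
\end{equation}
Replacing $L_\ell$ by a ramified line therefore lowers $m$ by one, as in \cite{MR}. So we may assume that $\Sel_\cL=Qx$ and $\Sel^*_\cL=Qy$.

Let $S$ be the set of $q$ with $\dim L_q=2$. Let $S'$ consist of the other nonsplit primes at which $L_q$ or $k/F$ is ramified. We take $\chi=\omega\xi$, where $\omega$ is the Teichm\"uller lift of $\cN\bmod p$ and $\xi^p=1$, with the following local behavior. At $S$, the character $\xi$ is trivial. At $q\in S'$, it is a character of order $p$ spanning $L_q$, multiplied by $\cN\bmod4$ if $p=2$ and $L_q$ is ramified. Above one split prime it is non-trivial at $w$ and trivial at $cw$, so that $\psi\ne1$. At all other nonsplit primes it is unramified.

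Such a $\xi$ exists by class field theory. Indeed, the elements of $k^\times/k^{\times p}$ whose valuations are divisible by $p$ outside the prescribed primes form a finite group. This group injects into $\prod\fo_{k,v}^\times/\fo_{k,v}^{\times p}$ for a suitable finite set of further split primes, and allowing ramification there removes the obstruction.

Let $q\in S'$ and put $\chi'=\cN/\chi\equiv1\pmod\pi$. On $G_{k_q}$ we have $\chi\ne1$ and $\chi'\ne1$. Hence $H^1(k_q,O(\chi'))$ is finite, generated by the cocycle $(\chi'-1)/\pi^b$ with $b$ maximal. By the choice of $\xi$, the reduction of this cocycle spans $L_q\otimes\mathbb F$. The $O$-valued cup product kills torsion, so $H^1(k_q,O(\chi))$ reduces into $L_q^\perp\otimes\mathbb F$. These groups are inverse limits of finite groups. We can therefore choose $C$ such that the same containments hold with $O/\pi^j$ in place of $O$, for all $j>C$ and all $q\in S'$.

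Apply Proposition \ref{PropHeeg}, choosing $\ell$ by Lemma \ref{Cheb}. Let $(\pi^j)$ be the annihilator of $z$, so $j>C$. By left exactness, $z$ comes from a class with coefficients in $O/\pi^j$. The reduction $\bar z$ of this class modulo $\pi$ corresponds to $\pi^{j-1}z$ and is nonzero. It is unramified and trivial at the primes listed for $z$. This follows from left exactness above $p$, and at the other primes from the fact that the relevant inertia or decomposition group acts trivially on the coefficients.

In case (i), $\bar z$ is a nonzero element of $\Sel_{c\cL}$ that vanishes at $\ell$. This contradicts $x_\ell\ne0$. In case (ii), (\ref{relax}) shows that $\bar z$ is a nonzero multiple of $y$. So $\pi^{j-1}z_\ell$ is nonzero and unramified. But $\pi^{j-1}z_\ell(\tau)=0$ implies $\pi^{j-1}z_\ell=0$. This contradiction proves the theorem.
\end{proof}

\section{Class Groups}

In this section, we deduce Theorems \ref{Main} and \ref{Vanish} from Theorem \ref{SelThm}. The passage from $\Gamma$ to $\mathbb Z_p$ uses a result of Monsky \cite{Mo}, whose proof is short.

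\begin{lemma}\label{Monsky}
If $0\ne\Theta\in\mathbb F_p[[\Gamma]]$, then $\rho(\Theta)\ne0$ in $\mathbb F_p[[T]]$ for generic $\rho$.
\end{lemma}
\begin{proof}
This is clear for $d=1$, and we use induction. By compactness we may work near one surjection, say $(1,0,\dots,0)$. Up to a unit, and apart from this point, $\rho=(1,p^Nb)$ with $N$ large and $b\in\mathbb Z_p^{d-1}$ primitive. Write $\Theta=\sum T_1^i\,\Theta_i(T_2,\dots,T_d)$. The ideal of all the $\Theta_i$ is generated by those with $i\le i_0$, for some $i_0$. For generic $b$, the least $T$-adic order $m$ of the series $b(\Theta_i)$ is finite. It is first attained at some $i_1\le i_0$. If $p^N>i_0$, then in $\rho(\Theta)=\sum T^i\,b(\Theta_i)^{p^N}$ exactly one term has the least order $i_1+p^Nm$.
\end{proof}

Let $\cL$ be as in Theorem \ref{SelThm}. Let $\Sigma$ consist of the primes of $k$ that divide $p$, ramify in $K$, or have $L_q$ different from the unramified line. Define $\Sel_\cL(k_\infty)$ to be the group of classes in $H^1(k_\infty,\mathbb F_p)$ that are unramified outside $\Sigma$, lie in $L_q$ above each nonsplit $q\in\Sigma$, and are trivial above the rest of $\Sigma$.

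\begin{proposition}\label{Spec}
For generic $k_\infty$, the $\mathbb F_p[[T]]$-corank of $\Sel_\cL(k_\infty)$ is $\max(0,n-d)$. This remains true if local triviality is weakened to lying in given finite subgroups.
\end{proposition}
\begin{proof}
By Lemma \ref{LemmaSplit}, for generic $k_\infty$ all primes in $\Sigma$ except the nonsplit ones are finitely decomposed. This gives the last sentence. By Shapiro's lemma, the corank is the dimension of the Selmer group over $k$ with coefficients in $\mathbb F_p((T))$. This group and $\Sel_\cL$ are the $H^1$ of two base changes of one perfect complex over $\mathbb F_p[[\Gamma]]$, the Selmer complex \cite{Ne1}. Their dimensions agree if $\rho$ does not kill certain nonzero minors of the differentials. Now apply Lemma \ref{Monsky}.
\end{proof}

Only finitely many $\cL$ are used below. Let $S$ now denote the set of nonsplit primes that ramify in $K/k$. These are tamely ramified, so $\zeta_p\in k_q$ for $q\in S$.

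\begin{proof}[Proof of Theorem \ref{Vanish}]
Let $G=\Gal(K_\infty/k_\infty)$. We have $\mu=0$ exactly when $X/pX$ is finite. Since $G$ is a $p$-group, this holds exactly when $\Hom(X,\mathbb F_p)^G$ is finite. By inflation--restriction, this group agrees, up to finite groups, with the group of classes in $H^1(k_\infty,\mathbb F_p)$ that become unramified over $K_\infty$. At $q\in S$, every local class becomes unramified, by Abhyankar's lemma. By Proposition \ref{Spec}, the corank is $\max(0,s-d)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $g_q$ be the number of primes of $K$ above $q$. Write $\Gal(K_\infty/k)\simeq G\times\mathbb Z_p$. Replacing $K$ by the fixed field of $\mathbb Z_p$ divides $\mu$ and each $g_q$ by $[K\cap k_\infty:k]$, and preserves ramification indices at nonsplit primes. So we may assume $K\cap k_\infty=k$.

If $S$ is empty, Theorem \ref{Vanish} applies. Otherwise, let $K'$ be the subfield of index $p$ in $K$, let $X'$ be its Iwasawa module, and let $X_0$ be the kernel of the surjection $X\to X'$. Put
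$$
m=\sum_i\max(0,s_{i1}-d).
$$

First we show that $p$ kills the localization $(X_0)_{(p)}$. For $q\in S$, let $\lambda_q$ be a character of order $p$ of the cyclic decomposition group. Let $\bar X$ be the quotient of $X$ by the Frobenius elements of the primes above $S$. The preceding proof, with $L_q=\mathbb F_p\lambda_q$, gives $\mu(\bar X)=0$. Since $\Gal(K/K')$ fixes the primes above $S$, it acts trivially on $X_{(p)}$. Its norm element therefore acts as $p$, and this element kills $X_0$.

Next we show that $\mu(X/pX)\le m$. Write $\mathbb F_p[G]=\mathbb F_p[t]/(t^{|G|})$, where $1+t$ generates $G$, and let $V_i\simeq\mathbb F_p[t]/(t^i)$ be the kernel of $t^i$. Let $A_i$ be the group of classes in $H^1(k_\infty,V_i)$ whose image in $H^1(k_\infty,\mathbb F_p[G])=H^1(K_\infty,\mathbb F_p)$ is unramified. Then $A_{|G|}=\Hom(X,\mathbb F_p)$, and $V_i/V_{i-1}=\mathbb F_p$ gives an exact sequence
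$$
A_{i-1}\to A_i\to H^1(k_\infty,\mathbb F_p).
$$
Classes in the image of $A_i$ are unramified wherever $K/k$ is unramified, and they lie in finite local subgroups above $\Sigma$. Suppose $q\in S$ and $g_q<i$. The decomposition group is generated by $1+t^{g_q}$. Locally, $V_i\to\mathbb F_p$ therefore factors through the non-split extension with basis $1,t^{g_q}$. So the classes in the image have zero cup product with $\lambda_q$, which confines them to a line. By Proposition \ref{Spec}, the image has corank at most $\max(0,s_{i1}-d)$. Now sum over $i$.

Finally we show that $\mu(X_0)\ge m$. We may assume $m>0$. Let $b$ be the largest $i$ with $s_{i1}>d$. Then $b$ is one of the $g_q$ with $q\in S$, so $K'$ has a subfield $M$ of degree $b$ over $k$. Chevalley's formula \cite{Ch} says that the number of ambiguous classes of a cyclic extension $L/M_n$ is
$$
\frac{h(M_n)\prod_{\mathcal P} e_{\mathcal P}}{[L:M_n]\,[\mathcal U:\mathcal U\cap N(L^\times)]},
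$$
where $\mathcal U$ is the unit group of the $n$th layer $M_n$ and the $e_{\mathcal P}$ are the ramification indices. Compare $L=K_n$ with $L=K_n'$. There are $p^n\sum_{q\in S}\min(g_q,b)$ primes of $M_n$ above $S$, and each ramification index is multiplied by $p$. The quotient of the two groups $\mathcal U\cap N(L^\times)$ is killed by $p$ and has at most $dbp^n$ generators. So the ratio of the two ambiguous class numbers has $p$-adic valuation at least
$$
p^n\Big(\sum_{q\in S}\min(g_q,b)-db\Big)-1=mp^n-1.
$$
Invariants and coinvariants of a finite module over a cyclic group have the same order. The norm from the class group of $K_n$ to that of $K'_n$ is surjective, so its kernel surjects onto the kernel on coinvariants. Therefore $\mu(X)-\mu(X')\ge m$.

Putting these together,
$$
m\le\mu(X_0)\le\mu(X[p])=\mu(X/pX)\le m.
$$
Thus $X_{(p)}$ has $m$ cyclic summands and $pX_{(p)}\simeq X'_{(p)}$. The number $s_{ij}$ for $K'$ equals $s_{i,j+1}$ for $K$, so the theorem follows by induction.
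\end{proof}

\section{Ihara's Lemma}\label{SectIhara}

We now begin the proof of Proposition \ref{PropHeeg}. For a finite set $N$ of primes of $F$ not dividing $p$, let $D=D_N$ be a quaternion algebra over $F$ with finite ramification set $N$ that is split at $i$ real places, where $i\in\{0,1\}$ and $i\equiv\#N+d\pmod2$. A compact open subgroup $U\subset\hat D^\times$ defines a finite set or a Shimura curve $Y_U$, of dimension $i$. If $D=M_2(\mathbb Q)$, we add the cusps. We always take $U$ maximal at $N$, and we make it neat by shrinking it at an auxiliary split prime.

Let $T_v$ be the usual Hecke operator and let $\langle v\rangle$ be translation by the central element $\varpi_v$. For a prime $\fr$ outside $N$ and the level, let $\alpha_\fr,\beta_\fr:Y_{U\cap U_0(\fr)}\to Y_U$ be the two degeneracy maps.

We need a form of Ihara's lemma at Eisenstein primes, but only for a well-chosen $\fr$. The following proof adapts the use of tori by Prasad and Rapinchuk \cite{PR} in the congruence subgroup problem. For sets of positive density in that problem, see \cite{Ra}.

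\begin{proposition}\label{Ihara}
Assume $i=1$. Let $v\notin N$ be a prime with $Nv>3$ at which $U$ is maximal, and put $\eta=T_v^2-(Nv+1)^2\langle v\rangle$. Suppose $u_1,u_2\in H^1(Y_U,E/O)$ satisfy $\alpha_\fr^*u_1+\beta_\fr^*u_2=0$ for all $\fr$ in a set $\mathcal P$ of upper Dirichlet density $\delta>0$. Then $\eta^2u_1=\eta^2u_2=0$.
\end{proposition}
\begin{proof}
By symmetry, consider $u_1$. We may remove the cusps and assume $v\notin\mathcal P$. Let $G$ be the norm one group of $D$. On the component of $Y_U$ through $b\in\hat D^\times$, the class $u_1$ gives a homomorphism
$$
\phi:A\to E/O,\qquad A=G(F)\cap V,\quad V=G(\hat F)\cap bUb^{-1}.
$$
For $\fr\in\mathcal P$, the group $G(F)\cap VG(F_\fr)$ is the amalgam of the stabilizers of two adjacent vertices of the tree at $\fr$ \cite[II.1.4]{Se}. The hypothesis therefore says that $\phi$ extends to this group. Put $V_{\mathcal P}=V\prod'_{\fr\in\mathcal P}G(F_\fr)$. We claim that
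\begin{equation}\label{conj}
\phi(\gamma^{-1}t\gamma)=\phi(t)\quad\text{if }\gamma\in G(F)\cap V_{\mathcal P}\text{ and }t,\,\gamma^{-1}t\gamma\in A.
\end{equation}
Use induction on the number of $\fr$ with $\gamma_\fr\notin V_\fr$. For such an $\fr$, strong approximation gives $\gamma_1\in G(F)\cap\gamma_\fr V$. Then $t_1=\gamma_1^{-1}t\gamma_1$ lies in $A$, and $\phi(t_1)=\phi(t)$ because $\phi$ extends at $\fr$. Replace $(t,\gamma)$ by $(t_1,\gamma_1^{-1}\gamma)$. This proves (\ref{conj}).

Let $L/F$ be quadratic, with norm one torus $T$. Quadratic characters are orthonormal with respect to Dirichlet density. By Bessel's inequality, with at most $4/\delta$ exceptions $L$, the primes of $\mathcal P$ that split in $L$ have upper density at least $\delta/4$. The quotient of $T(\hat F)\simeq\hat L^\times/\hat F^\times$ by the closure of $T(F)\prod'_{\fr\in\mathcal P}T(F_\fr)$ is the Galois group of an abelian extension of $L$ in which these primes split completely. So, for non-exceptional $L$, its order is at most $2/\delta$. Fix a common multiple $n$ of these orders.

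Let $g=\diag(\varpi_v^n,\varpi_v^{-n})\in G(F_v)$ and choose $\gamma_0\in G(F)\cap gV$. Consider the $t\in V\cap gVg^{-1}$ with the following two properties. First, $t_v$ is the conjugate of a regular diagonal matrix by some $h$ with $hgh^{-1}\in gV$. Second, at a fixed large prime, unramified in all exceptional fields, $t$ generates a ramified quadratic field. These $t$ form a non-empty open set $\Omega$.

Let $t\in G(F)\cap\Omega$. Then $L=F(t)$ is not exceptional and $hgh^{-1}$ is an $n$th power in $T(F_v)$. Hence $T(F)$ contains an element $\gamma_0\gamma$ with $\gamma\in V_{\mathcal P}$. This element commutes with $t$, so (\ref{conj}) gives
$$
\phi(\gamma_0^{-1}t\gamma_0)=\phi(t).
$$
Both sides are homomorphisms in $t$, and $G(F)\cap\Omega$ contains a coset of a congruence subgroup. So they agree on a congruence subgroup.

By Chevalley's theorem on congruence subgroups of units \cite{Ch2}, a cohomology class whose homomorphisms all vanish on congruence subgroups of $G(F)$ vanishes at some smaller level. If the original level is maximal at $v$, it need not be shrunk there, since $\SL_2(\fo_v)$ is perfect. The argument above applies to every $b$ and to every conjugate of $g$. Hence the image of $u_1$ in $\varinjlim_{U'}H^1(Y_{U'},E/O)$ is fixed by the conjugates of $g$, and these generate $\SL_2(F_v)$.

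On such a vector, $T_v$ acts as $(Nv+1)\diag(\varpi_v,1)$ and $\diag(\varpi_v,1)^2$ acts as $\langle v\rangle$, so $\eta$ acts as zero. Therefore $\eta u_1$ vanishes on some Galois cover $Y_{U'}$ with $U'_v=U_v$. It then lies in $H^1(\Gal(Y_{U'}/Y_U),H^0(Y_{U'},E/O))$, which is killed by $\eta$.
\end{proof}

\section{An Eisenstein Eigenform}\label{SectEis}

Let $S,S',\chi,\psi$ be as in Proposition \ref{PropHeeg}. Since $\#S=d$, the algebra $B=D_S$ is totally definite. Since the primes of $S$ are nonsplit, we may embed $k$ in $B$. For $v\notin S$, identify $B_v$ with $M_2(F_v)$ so that $k_v$ acts by multiplication in an $\fo_v$-basis $(\vartheta,1)$ of $\fo_{k,v}$. Write $\sU_v=\sum_{u\bmod v}\mat{\varpi_v}{u}{0}{1}$ and $\sU_p=\sum_{u\in\fo_p/p}\mat{p}{u}{0}{1}$.

\begin{theorem}\label{Eigen}
There is a continuous function $f:B^\times\backslash\hat B^\times\to O$, nonzero modulo $\pi$, with the following properties.
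\begin{enumerate}
\item[(a)] It is right invariant under a compact open subgroup $U^p$ away from $p$ that is maximal at the nonsplit primes outside $S'$. Also, $T_vf=(\psi(v)+Nv)f$ for almost all $v$.
\item[(b)] It satisfies $f(bz)=\chi^c(z)f(b)$ for $z\in Z$, and it is right invariant under $B_q^\times$ for $q\in S$.
\item[(c)] A matrix $\mat{a}{*}{0}{a'}\in\GL_2(\fo_p)$ acts on it by $\cN(a/a')\psi(a')$, and $\sU_\fp f=\cN(\varpi_\fp)f$ for $\fp\mid p$. In particular, $\sU_pf=f$.
\end{enumerate}
\end{theorem}

We start with some Hida theory for $D_N$. Let $U_m$ be the product of $U^p$ and the group of matrices congruent to $\mat1*01$ modulo $p^m$. Let $\mathbb T$ be the diagonal subgroup of $\GL_2(\fo_p)$, let $e=\lim\sU_p^{n!}$, and put
$$
\mathbb L=\varinjlim_m eH^i(Y_{U_m},E/O),\qquad \mathbb M=\varprojlim_m eH_i(Y_{U_m},O).
$$
These modules are dual. The transition maps for $\mathbb L$ are injective, and $\mathbb M$ is finitely generated over $O[[\mathbb T]]$ \cite{Hi1,Hi2}. (For every $p$, this follows from Hochschild--Serre, since $\sU_p$ lowers the $U_0(p^m)$-level and $e$ kills $H^0$ and $H^2$ of a curve.)

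Fix a large prime $v_1$ with $\psi(v_1)\ne1$. We consider only levels $U^p$ that are of type $U_1(v^n)$, $n\ge1$, at $v\in S'$, and are maximal at $v_1$ and at the other nonsplit primes. Let $\mathcal H$ be the algebra over $O[[\mathbb T]]$ generated by the $T_v$ and $\langle v\rangle^{\pm1}$ outside $N$ and the level, and by the $\sU_v$ for $v\mid p$ and $v\in S'$. Define $\epsilon:\mathcal H\to O$ by
$$
T_v\mapsto1+\frac{\psi(v)}{Nv},\qquad\langle v\rangle\mapsto\frac{\psi(v)}{Nv^2},\qquad\sU_v\mapsto1,\qquad\diag(a,a')\mapsto(\psi\cN^{-2})(a').
$$
We say that $\epsilon$ \emph{occurs} for $N$ if $\mathbb M\otimes_{\mathcal H,\epsilon}E\ne0$ for some $U^p$. By Nakayama's Lemma, this means that $\epsilon$ kills every operator that annihilates the ordinary weight $2$ forms on $D_N$ of all levels $U_m$. By the Jacquet--Langlands correspondence, this property is preserved when split primes are removed from $N$.

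\begin{lemma}\label{Start}
The system $\epsilon$ occurs for $N=\emptyset$.
\end{lemma}
\begin{proof}
Let $\mathfrak n$ be the product of $p$, the primes in $S'$, and the conductor of the totally even character $\psi$. For $w=2(p-1)p^n$, let $\mathcal E$ be the Hilbert Eisenstein series of parallel weight $w$ and level $\mathfrak n$ whose coefficient at $\mathfrak a$ is
$$
\sum_{\mathfrak b\mid\mathfrak a,\ (\mathfrak b,\mathfrak n)=1}\psi(\mathfrak b)N\mathfrak b^{w-1}.
$$
Its Hecke eigenvalues tend $p$-adically to $\epsilon$ as $n\to\infty$. Choose split primes $\fr'=(\varrho')$ and $\fr=(\varrho)$, different from $v_1$, with totally positive generators $\varrho'\equiv1\bmod\mathfrak n$ and $\varrho\equiv1\bmod\mathfrak n\fr'$. Put
$$
\mathcal E'(z)=\mathcal E(z)-\mathcal E(\varrho'z),\qquad\mathcal E''(z)=\mathcal E'(z)-\mathcal E'(\varrho z).
$$
Both have integral expansions at infinity, with first coefficient $1$.

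The cusps are of two types, according to the two double cosets of the Borel and Iwahori subgroups at $\fr$. The constant term of $\mathcal E'$ is a vector in an induced representation that is spherical at $\fr$. So the constant term of $\mathcal E'(\varrho z)$ equals that of $\mathcal E'$ at cusps of the first type, and equals $N\fr^{-w}$ times that of $\mathcal E'$ at cusps of the second type.

By a result of Hida (\cite[Lemma 1.4.2]{Wi}; see \cite[Theorem 8.8]{DK} for this version), there is a form $V\equiv1\pmod p$ of level one and weight $w_0>2$ divisible by $p-1$. Let $V'$ be an Eisenstein series of weight $w_0$ and level $\Gamma_0(\fr)$ whose constant terms are $0$ at cusps of the first type and agree with those of $V$ at cusps of the second type. Its coefficients are algebraic with bounded denominators. Then
$$
V^{p^n-1}\big(V\mathcal E''-(1-N\fr^{-w})V'\mathcal E'\big)
$$
is a cusp form of weight $w+p^nw_0$. It is congruent to $\mathcal E''$ modulo $\pi^{n'}$, where $n'\to\infty$ with $n$. Taking first coefficients, and decreasing $n'$ if necessary, we see that $\epsilon\bmod\pi^{n'}$ factors through the ordinary cuspidal Hecke algebra of this weight and of level $\mathfrak n\fr\fr'$.

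Hida's theorem on independence of the weight \cite{Hi1,Hi2} says that this algebra is a quotient of the ordinary Hecke algebra of weight $2$ and level $\mathfrak n\fr\fr'p^\infty$. Here $T_v$ and $\sU_v$ correspond, and $\langle v\rangle$ acts in weight $w'$ as $Nv^{w'-2}$ times the nebentypus. Now let $n\to\infty$ and transfer to $D_\emptyset$.
\end{proof}

\begin{lemma}\label{Raise}
Suppose $\epsilon$ occurs for $N$. If $i=0$, it occurs for $N\cup\{q\}$ for every $q\in S\setminus N$. If $i=1$, it occurs for $N\cup\{\fr\}$ for some split prime $\fr\notin N$.
\end{lemma}
\begin{proof}
Let $\fr\ne v_1$ be a prime outside $N$ and the level, with $\psi(\fr)=1$. Every $q\in S\setminus N$ has this property. Let $\mathbb L'$ and $\mathbb M'$ be the modules of level $U^p\cap U_0(\fr)$, and let $\mathbb K_\fr$ be the kernel of $\alpha_\fr^*+\beta_\fr^*:\mathbb L^2\to\mathbb L'$.

Let $\mathcal H_0=O[[\mathbb T]][T_{v_1},\langle v_1\rangle^{\pm1}]$. Poincar\'e duality, followed by translation by $\mat{0}{1}{p^m}{0}$, identifies $eH_i(Y_{U_m},E/O)$ with $eH^i(Y_{U_m},E/O)$. It takes transfer maps to pullbacks, and it twists the action of $\mathcal H_0$ by the involution
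$$
T_{v_1}^*=\langle v_1\rangle^{-1}T_{v_1},\qquad\langle v_1\rangle^*=\langle v_1\rangle^{-1},\qquad\diag(a,a')^*=\diag(a',a)^{-1}.
$$
Put $\epsilon^*(t)=\epsilon(t^*)$. We first arrange that
\begin{equation}\label{nocopy}
\mathbb K_\fr\text{ contains no copy of $E/O$ on which $\mathcal H_0$ acts by $\epsilon$ or $\epsilon^*$.}
\end{equation}

If $i=0$, the functions in $\mathbb K_\fr$ are invariant under $\SL_2(F_\fr)$. By strong approximation they factor through $\Nrd$. The degree of $\sU_p$ is divisible by $p$, so $e$ kills them. Hence $\mathbb K_\fr=0$ for every $\fr$.

If $i=1$, let $\eta$ be the operator of Proposition \ref{Ihara} at $v_1$. We have
$$
\epsilon(\eta)=(1-\psi(v_1))(1-\psi(v_1)Nv_1^{-2})\ne0,
$$
and $\epsilon^*(\eta)$ is a unit multiple of this. Only finitely many elements of $\mathbb L^2$ are eigenvectors for $\epsilon$ or $\epsilon^*$ with annihilator $(\pi\epsilon(\eta)^2)$. The split primes with $\psi(\fr)=1$ have positive density. If (\ref{nocopy}) failed for all of them, one of these elements would lie in $\mathbb K_\fr$ for a set of $\fr$ of positive upper density. This contradicts Proposition \ref{Ihara}.

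By (\ref{nocopy}) and Nakayama's Lemma, $\mathbb K_\fr$ is killed by elements $t_1,t_2\in\mathcal H_0$ with $\epsilon(t_1)\ne0$ and $\epsilon(t_2^*)\ne0$. Let $P^*:\mathbb M^2\to\mathbb M'$ be the transfer and let $P_*:\mathbb M'\to\mathbb M^2$ be the pushforward. The cokernel of $P_*$ is dual to $\mathbb K_\fr$, so $t_1$ kills it. The matrix $P_*P^*$ has determinant $(N\fr+1)^2-\langle\fr\rangle^{-1}T_\fr^2$, which $\epsilon$ kills because $\psi(\fr)=1$. From the exact sequence
$$
\operatorname{Coker}P^*\to\operatorname{Coker}P_*P^*\to\operatorname{Coker}P_*,
$$
we find that $\epsilon$ lies in the support of $\operatorname{Coker}P^*$. (The operators at $\fr$ are now omitted from $\mathcal H$.)

At each level $m$, the torsion of $\operatorname{Coker}P^*$ is a quotient of the kernel of $P^*\otimes E/O$. By the duality above, $t_2^*$ kills it. The torsion-free quotient involves only forms that are new at $\fr$, and these transfer to $D_{N\cup\{\fr\}}$. So if $t\in\mathcal H$ annihilates the ordinary forms on $D_{N\cup\{\fr\}}$ of all levels $U_m$, then $tt_2^*$ kills $\operatorname{Coker}P^*$. Hence $\epsilon(t)=0$.
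\end{proof}

We also need a local fact. For a pair $\nu=(\nu_1,\nu_2)$ of smooth characters of $F_v^\times$, let $I(\nu)$ be the unnormalized induction from the lower triangular group $\bar P$. Let $\phi_0\in I(\nu)$ be the function supported on $\bar P\mat{1}{\fo_v}{0}{1}$ that equals $1$ on $\mat{1}{\fo_v}{0}{1}$. Suppose that a smooth representation has central character $\nu_1\nu_2$, that a vector $f$ in it transforms by $\nu$ under the upper triangular subgroup of $\GL_2(\fo_v)$, and that $\sU_vf=\nu_1(\varpi_v)f$. Then
\begin{equation}\label{adj}
\text{there is a $\GL_2(F_v)$-map from $I(\nu)$ that sends $\phi_0$ to $f$.}
\end{equation}
In characteristic $0$, this is Bernstein's second adjointness \cite{Bu}. Over $\mathbb F$ with $v\mid p$, it is Emerton's adjunction for ordinary parts \cite{Em}.

\begin{proof}[Proof of Theorem \ref{Eigen}]
Start from Lemma \ref{Start} and apply the two cases of Lemma \ref{Raise} alternately until $N\supseteq S$. Then remove the split primes. We find that $\epsilon$ occurs for $N=S$. This gives a nonzero continuous function $f_0:B^\times\backslash\hat B^\times\to O$ with eigenvalues $\epsilon$.

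The Galois representations of the weight $2$ forms give a continuous trace function from $G_F$ to the image of $\mathcal H$ in $\operatorname{End}\mathbb M$, with $\tr(\mathrm{Frob}_v)=T_v$. By Chebotarev, $\epsilon\circ\tr=1+\psi/\cN$. For $q\in S$, let $W_q$ be translation by a uniformizer of $B_q$. Local-global compatibility \cite{Ca} gives $\tr(\mathrm{Frob}_q)=(Nq+1)W_q$. Hence $W_qf_0=Nq^{-1}f_0$.

Put $f=f_0\cdot(\cN\circ\Nrd)$. It has central character $\psi$, it is invariant under $B_q^\times$ for $q\in S$, and it satisfies (a) and (c). Property (b) can fail only at $S'$ and at finitely many split primes. We correct it one prime $v$ at a time, replacing $f$ by a nonzero vector in the $E$-span $\Pi$ of its $\GL_2(F_v)$-translates. This does not affect the other primes.

The space $\Pi$ has no nonzero $\SL_2(F_v)$-invariant vector. Such a vector would be a bounded function factoring through $\Nrd$, and this is incompatible with being fixed by $\sU_p$.

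Let $v\in S'$. Apply (\ref{adj}) with $\nu=(\cN,\psi/\cN)$. Since $\nu_1\ne\nu_2$, a proper quotient of $I(\nu)$ has dimension at most $1$. So $I(\nu)\to\Pi$ is injective. Because $\GL_2(F_v)=\bar Pk_v^\times$ and $\bar P\cap k_v^\times=F_v^\times$, the space $I(\nu)$ contains every smooth character of $k_v^\times$ extending $\psi$, and in particular $\chi^c$.

Let $v$ be split. Then $k_v^\times$ is conjugate to the diagonal torus. The unipotent subgroup acts non-trivially on $\Pi$, so, after extending scalars, $\Pi$ contains the Kirillov representation $C_c^\infty(F_v^\times)$ of the group $\mat**01$ \cite{BZ}. Hence every smooth character of $\fo_{k,v}^\times$ extending $\psi$ occurs in $\Pi$.

Finally, scale $f$ so that it is integral and nonzero modulo $\pi$.
\end{proof}

\section{Non-vanishing}\label{SectTheta}

For $\mathbf n=(n_\fp)_{\fp\mid p}$, put
$$
a_{\mathbf n}=(\diag(p^{n_\fp},1))_\fp,\qquad C_{\mathbf n}=\prod_\fp(1+p^{n_\fp}\fo_{k,\fp}).
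$$
We write $a_n$ and $C_n$ when all $n_\fp$ equal $n$. The element $\alpha+\beta\vartheta$ has matrix $\mat{\alpha+\beta\operatorname{Tr}\vartheta}{\beta}{-\beta N\vartheta}{\alpha}$. Multiplying matrices shows that, for $n\ge m$, we have $a_n^{-1}C_na_n\subset U_m$ and
\begin{equation}\label{dist}
\sU_p[a_n]=\sum_{t\in C_n/C_{n+1}(1+p^n\fo_p)}[ta_{n+1}]
\end{equation}
as sums of cosets modulo $U_m$. The same holds for each $\fp$ separately. Also, $k^\times\cap ZC_{\mathbf n}=F^\times$ for large $\mathbf n$, since the groups $(k^\times\cap ZC_{\mathbf n})/F^\times$ are finite and have trivial intersection.

It follows that, for each $r$ and all large $\mathbf n$, the elements
$$
\theta_{\mathbf n}=\cN(\det a_{\mathbf n})^{-1}\sum_{t\in\hat k^\times/k^\times ZC_{\mathbf n}}\chi^c(t)^{-1}f(ta_{\mathbf n})\,[t]\ \in\ (O/\pi^r)[\Gamma/C_{\mathbf n}]
$$
are well defined and compatible. They define $\theta\in O[[\Gamma]]$. Note that $\cN(\det a_n)=1$.

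\begin{proposition}\label{Theta}
The element $\theta$ is a unit of $R$.
\end{proposition}
\begin{proof}
We work modulo $\pi$. Fix $\fP\mid p$. We need the following result of Cornut and Vatsal \cite[Theorem 2.9, Corollary 2.10]{CV}. By a \emph{fiber}, we mean a fiber of $\Nrd:B^\times\backslash\hat B^\times/U\to F_+^\times\backslash\hat F^\times/\Nrd U$.

\begin{proposition}\label{CV}
Let $\mathcal T\subseteq\hat k^\times$ be an open subgroup containing $k^\times$, and let $\delta_1,\dots,\delta_j\in\hat k^\times$ have $\fP$-components that are distinct modulo $k^\times F_\fP^\times$. Let $b\in\hat B^\times$. For all $y\in bB_\fP^\times$ outside finitely many classes in $k^\times\backslash\hat B^\times/U$, the tuples $(\delta_ity)_i$ with $t\in\mathcal T$ cover the product of the fibers through the points $\delta_iy$.
\end{proposition}

Let $\Delta_0$ be the torsion subgroup of $\prod_{\fp\ne\fP}k_\fp^\times/F_\fp^\times$. If an idele with trivial $\fP$-component lies in $k^\times Z$, then it lies in $Z$. Also, $k_v^\times/F_v^\times\fo_{k,v}^\times$ is torsion-free for split $v$. Hence $\Delta_0$ injects into $\Delta$, and its image consists exactly of the elements whose $\fP$-component lies in $k^\times F_\fP^\times$. So representatives $\delta_1=1,\delta_2,\dots,\delta_j$ of $\Delta/\Delta_0$ satisfy the hypothesis of Proposition \ref{CV}.

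Fix large $n_\fp$ for $\fp\ne\fP$. Write $a_{\mathbf n}=a'a''$, where $a''$ is the component at $\fP$, and put
$$
f'(b)=\sum_{\delta\in\Delta_0}\chi^c(\delta)^{-1}f(b\delta a').
$$
We claim that $f'\ne0$. Treat one $\fp\ne\fP$ at a time, using (\ref{adj}). Since $k_\fp^\times\cap\bar P=F_\fp^\times$, the translates $\delta_\fp a'_\fp\phi_0$ are supported on small disjoint balls in $\mathbb P^1(F_\fp)$. Their weighted sum is therefore nonzero and vanishes somewhere. By Barthel and Livn\'e \cite{BL}, a proper nonzero subrepresentation of $I(\nu)$ over $\mathbb F$ is a line spanned by a nowhere vanishing function. So the sum generates $I(\nu)$, and its image is nonzero. This proves the claim.

Since $\sU_\fP f'$ is a nonzero multiple of $f'$, the function $f'$ does not factor through $\Nrd$. So it is non-constant on some fiber. The subgroup $F_+^\times N(\hat k^\times)$ has index $2$ in $\hat F^\times$, and it does not contain $\Nrd B_q^\times=F_q^\times$ for $q\in S$. Because $f'$ is invariant under $B_q^\times$, it is non-constant on a fiber over each of the two cosets. Therefore, for every $n_\fP$, there is a $t_0$ in a fixed finite subset of $\hat k^\times$ such that $f'$ is non-constant on the fiber through $t_0a''$.

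Let $\mathcal T=\ker\chi^c$. For $t\in\mathcal T$, the coefficient of $[tt_0]$ in $\theta_{\mathbf n}$ is a fixed unit times
$$
\sum_i\chi^c(\delta_i)^{-1}f'(\delta_itt_0a'').
$$
The points $t_0a''$ have unbounded conductor. So, for large $n_\fP$, Proposition \ref{CV} lets us change the term $i=1$ while keeping the other terms fixed. Hence some coefficient is nonzero.
\end{proof}

\section{Heegner Points}\label{SectHeeg}

We now prove Proposition \ref{PropHeeg}. In this section, a \emph{constant} is a nonzero element of $O$ that is independent of $r$ and $\ell$.

Shrink $U^p$ at $S'$ and at split primes so that it is neat and is normalized by $Z$. Fix $m_0\ge1$ such that $\psi$ is trivial on $1+p^{m_0}\fo_p$. Given $r$, choose $m\ge m_0$ so that $f\bmod\pi^r$ is invariant under $U=(1+p^{m_0}\fo_p)U_m$. The group $Z_0=F^\times(Z\cap U)$ does not depend on $r$, and it has finite index $h$ in $Z$.

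Let $F'$ contain the fields named in the proposition and the totally real class field of $F^\times(\hat F^\times\cap U)$. Let $\ell$ be a large prime with Frobenius $c$ in $\Gal(F'/F)$. Then $\ell$ is inert in $k$, and
$$
k_\ell^\times\subset Z_0,\qquad\psi(\ell)=1,\qquad N\ell\equiv-1\pmod{\pi^r}.
$$

\subsection{The curve}
Embed $k$ in $B'=D_{S\cup\{\ell\}}$, and identify $\hat B'$ with $\hat B$ away from $\ell$, compatibly with $k$. Let $Y/F$ be the Shimura curve of $B'$ whose level is $U$ away from $\ell$ and maximal at $\ell$. We use the model on which the Artin symbol of $t\in\hat k^\times$ sends the CM point $[z_0,b]$ to $[z_0,tb]$. Let $J$ be the Jacobian and put
$$
H=e\,(T_pJ\otimes O).
$$
The Hecke operators, among which we count $\mathbb T$, $Z$, and the $W_q$ for $q\in S\cup\{\ell\}$, act on $H$ through their action on divisors. They commute with $G_F$, and $W_\ell^2=1$. We use the following standard facts.

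\begin{enumerate}
\item[(A)] The space $H\otimes\bar E$ is a sum of $2$-dimensional representations. At a prime $v$ outside the level and the discriminant, $J$ has good reduction, and $\mathrm{Frob}_v$ has trace $T_v$ and determinant $Nv\langle v\rangle$. For $q\in S\cup\{\ell\}$ there is a saturated Hecke submodule $H_q^+$, the toric part, such that $G_{F_q}$ acts on $H/H_q^+$ by the unramified character $\mathrm{Frob}_q\mapsto W_q$, and on $H_q^+$ by $\cN$ times this character \cite{Ca}.

\item[(B)] For $\fp\mid p$ there is a saturated Hecke submodule $H_\fp^+$, stable under $G_{F_\fp}$, on which inertia acts by $a\mapsto\cN(a)\diag(1,a)$ for $a\in\fo_\fp^\times$. Inertia acts on $H/H_\fp^+$ through a finite quotient. (This is \cite[Theorem 2]{Wi}, applied to twists.)

\item[(C)] Over $k_\ell$, the curve $Y$ has a regular semistable model and $J$ has split toric reduction. The vertices of the dual graph form two copies of $B^\times\backslash\hat B^\times/U$, compatibly with the Hecke operators away from $\ell$. The copies are interchanged by $W_\ell$ and joined by the correspondence $T_\ell$. For $t\in\hat k^\times$, the point $[z_0,ta_n]$ reduces to the vertex $t_1ta_n$ of the first copy, where $t_1\in\hat k^\times$ is fixed.

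\item[(D)] The Kummer class of a point of $J(k_\ell)$ is represented by a cocycle with values in the toric part. The toric part modulo the image of $\tau-1$ is the $p$-part of the component group, and the value of the cocycle at $\tau$ gives the image of the point in this group. The component group is also the group of divisors on the graph, of degree zero on each connected component, modulo the image of the Laplacian. A divisor on $Y$ maps to its reduction.
\end{enumerate}
Facts (C) and (D) are the theorems of \v Cerednik--Drinfeld, Grothendieck and Raynaud. See \cite[\S1]{Ne2} and \cite{BD}.

\subsection{A reducible quotient}
Consider the function on the vertices that equals $f$ on the first copy and $-f$ on the second. Both $T_\ell f$ and $(N\ell+1)f$ vanish modulo $\pi^r$, so this function kills the image of the Laplacian. By (D), it defines
$$
\phi:H_\ell^+/(\tau-1)H\to O/\pi^r.
$$
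This map is Hecke-equivariant for the eigenvalues of $f$, with $W_\ell$ acting as $-1$.

Let $\sigma\in G_{F_\ell}$ be a Frobenius element, and define $\Phi_0(u)=\phi((\sigma-W_\ell)u)$ for $u\in H$. Since $\sigma$ acts on $H_\ell^+$ as $N\ell\cdot W_\ell$, the map $\Phi_0$ is invariant under $G_{F_\ell}$ and equals $2\phi$ on $H_\ell^+$. Put $\Phi=8\Phi_0$.

\begin{lemma}\label{CH}
If $a,b\in O[G_F]$ satisfy $\psi(a)\equiv\cN(b)\equiv0\pmod{\pi^r}$, then $\Phi(abH)=0$.
\end{lemma}
\begin{proof}
Let $I$ be the ideal of Hecke operators whose eigenvalue vanishes modulo $\pi^r$. Then $\Phi_0$ factors through $H/IH$. By (A) and Chebotarev, the trace and determinant of $G_F$ are $\psi+\cN$ and $\psi\cN$ modulo $I$. Any $2\times2$ matrices satisfy
$$
xyx=\tr(xy)\,x-\det(x)(\tr(y)-y),
$$
so this identity holds on $H$. Take $x=x_\pm=1\pm\sigma$. Since $\psi(\sigma)=1$ and $\cN(\sigma)\equiv-1$, on $H/IH$ we obtain
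$$
x_+yx_+=2\psi(y)x_+,\qquad x_-yx_-=2\cN(y)x_-.
$$
Therefore every term in the expansion of
$$
4x_+ab=x_+a(x_++x_-)b(x_++x_-)
$$
acts as zero. Since $\Phi_0(x_+u)=2\Phi_0(u)$, the lemma follows.
\end{proof}

Let $M$ be the quotient of $H$ by the largest $G_F$-submodule contained in $\ker\Phi$. It is finite, and the Hecke operators act on it by their eigenvalues. Let $M_1$ be the sum of the submodules $(g-\cN(g))M$ for $g\in G_F$, and let $M_2=M/M_1$. Then $G_F$ acts on $M_2$ by $\cN$. By Lemma \ref{CH}, it acts on $M_1$ by $\psi$.

Now restrict to $G_k$, where $\psi=\chi\chi^c$, and twist by $(\chi^c)^{-1}$. We obtain an exact sequence
\begin{equation}\label{seq}
0\to M_1'\to M'\to M_2'\to0,
\end{equation}
with $G_k$ acting on $M_1'$ by $\chi$ and on $M_2'$ by $\cN/\chi^c$.

\subsection{The cohomology class}
For large $n$, the point $[z_0,a_n]$ is defined over the class field $\mathcal K_n$ of $k^\times Z_0C_n$. Since $e$ kills degrees, we have a point
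$$
P_n=\sU_p^{-n}e[z_0,a_n]\in J(\mathcal K_n)\otimes\mathbb Z_p.
$$
By (\ref{dist}), these points are compatible under traces. Their Kummer classes therefore define a class over $k$ with coefficients in $H\otimes O[[\Gal(\mathcal K_\infty/k)]]$. Apply $t\mapsto\chi^c(t)^{-1}[t]\in O[[\Gamma]]$ and the projection $H\to M$. The result is a class
$$
\kappa\in\bH(M').
$$
By good reduction, it is unramified at the nonsplit primes outside $S\cup S'\cup\{\ell\}$. Write $M_v^+$ for the image of $H_v^+$ in $M'$.

\begin{lemma}\label{Local}
\begin{enumerate}
\item[(a)] For $w\mid\fp\mid p$, the class $\kappa_w$ vanishes in $\bH_w(M'/M_\fp^+)$.
\item[(b)] For $q\in S$, the class $2h\kappa_q$ vanishes in $\bH_q(M'/M_q^+)$.
\item[(c)] The class $\kappa_\ell$ vanishes in $\bH_\ell(M'/M_\ell^+)$. The homomorphism $\Phi\circ\kappa_\ell:G_{k_\ell}\to R/\pi^r$ takes values in the ideal $(16h)$, and its value at $\tau$ generates this ideal.
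\end{enumerate}
\end{lemma}
\begin{proof}
(a) Kummer classes lie in the Bloch--Kato group $H^1_f$. By (B), their images with coefficients in $H/H_\fp^+$ become unramified after a finite base change that does not depend on $n$. So their images with coefficients in the finite quotient of $M$ lie in subgroups of bounded order that are stable under the decomposition group. They are therefore all fixed by one open subgroup of the decomposition group in $\Gal(\mathcal K_\infty/k)$. By Lemma \ref{LemmaSplit}, the image of $\kappa_w$ is killed by $\gamma-1$ for some $\gamma\ne1$ in $\Gamma$. This element is a unit of $R$.

(b) Over a finite extension of $F_q$, the $p$-adic completion of the group of points of $J$ is finite. So the local Kummer classes are torsion. By (A), the torsion in $H^1$ with coefficients in $H/H_q^+$ is killed by the order of $W_q$. This order divides $2h$.

(c) The first statement follows from (D). The prime $\ell$ splits completely in $\mathcal K_n/k$. Hence $\Phi\circ\kappa_\ell$ is the limit of the sums
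$$
\sum_{t\in\Gal(\mathcal K_n/k)}\chi^c(t)^{-1}\,(\Phi\circ c_t)\,[t],
$$
where $c_t$ is a local Kummer cocycle of $tP_n$. By (D), we have $\Phi\circ c_t=16\,\phi\circ c_t$. An element of $Z$ acts on $tP_n$ as the corresponding Hecke operator, so Theorem \ref{Eigen}(b) shows that the summand is invariant under $Z$. The image of $Z$ in $\Gal(\mathcal K_n/k)$ has order $h$. So all values are multiples of $16h$. By (C) and (D), $\phi(c_t(\tau))$ is $f(t_1ta_n)$ times a fixed unit. The value at $\tau$ is therefore $16h\theta$ times a unit. Now apply Proposition \ref{Theta}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropHeeg}]
Before twisting, inertia at $\fp$ acts on $M_\fp^+$ by $\psi$, by (B) and Theorem \ref{Eigen}(c). It acts on $M_2$ by $\cN$. So the image of $M_\fp^+$ in $M_2$ is killed by a constant $\psi(g)-\cN(g)$. Similarly, $\sigma$ acts on $M_\ell^+$ by $1$ and on $M_2$ by $-1$, so the image of $M_\ell^+$ is killed by $2$. By Lemma \ref{Local}, there is a constant $c_1$ such that the image $\kappa_2$ of $c_1\kappa$ in $\bH(M_2')$ is trivial at $\ell$ and above $p$.

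The module $M_2'$ is a direct sum of modules $(O/\pi^a)(\cN/\chi^c)$ with $a\le r$. If $\pi^C\kappa_2\ne0$, then a component of $\kappa_2$ satisfies (i).

Otherwise, (\ref{seq}) shows that $\pi^Cc_1\kappa$ comes from a class $\kappa_1\in\bH(M_1')$. It is unramified at the nonsplit primes outside $S\cup S'\cup\{\ell\}$, since inertia acts trivially on $M'$ there.

Let $q\in S$. Since $W_q$ acts on $M$ as $1$, the group $G_{k_q}$ acts trivially on $M'/M_q^+$. By Lemma \ref{Local}(b), $2h\kappa_1$ therefore vanishes in $\bH_q(M_1'/(M_1'\cap M_q^+))$. Frobenius acts on $M_1$ as $1$ and on $M_q^+$ as $Nq$, so $Nq-1$ kills $M_1'\cap M_q^+$.

Put $c_2=2h\prod_{q\in S}(Nq-1)$. The map $\Phi:M_1'\to(O/\pi^r)(\chi)$ is $G_k$-equivariant, and we have shown that
$$
z=c_2\Phi(\kappa_1)\in\bH((O/\pi^r)(\chi))
$$
is trivial at $S$. Since $\Phi$ is $G_{k_\ell}$-invariant on all of $M'$, we have $z_\ell=\pi^Cc_1c_2\,\Phi\circ\kappa_\ell$. By Lemma \ref{Local}(c), every value of $z_\ell$ is a multiple of $z_\ell(\tau)$. Finally, $\pi^Cz\ne0$ provided that $r$ was chosen larger than the valuation of the constant $16h\pi^{2C}c_1c_2$. So (ii) holds.
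\end{proof}

This completes the proofs of Theorems \ref{Main} and \ref{Vanish}.

\section{Examples}\label{SectEx}

Corollary \ref{Cor} determines $\mu$ in every example that was left open in \cite{HW}.

\subsection{$\mathbf{p=3}$} Let $k=\mathbb Q(\sqrt{-3})$ and $K=k(\sqrt[3]{a})$, with $a$ cube-free. Then $s$ is the number of prime factors of $a$ that are $2$ mod $3$. We obtain $\mu=1$ for $a=94,115,205,295$, and $\mu=2$ for $a=5\cdot11\cdot173$ and $a=17\cdot53\cdot71$. When $a$ is prime, $\mu=0$.

\subsection{$\mathbf{p=2}$} Let $k=\mathbb Q(i)$ and $K=k(\sqrt a)$, with $a$ squarefree. Then $s$ is the number of prime factors of $a$ that are $3$ mod $4$. We obtain $\mu=4$ for $a=3\cdot7\cdot11\cdot19\cdot23$ and $a=3\cdot7\cdot11\cdot19\cdot31$, as predicted in \cite{HW}. The first few layers suggested $\mu=3$ for $a=3\cdot7\cdot19$, and possibly $\mu>0$ for $a=47$. The true values are $2$ and $0$.

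\subsection{Cyclotomic fields} Let $p$ be odd and let $k=\mathbb Q(\zeta_p)$, the base field of Iwasawa's original examples. Let $K=k(\sqrt[p]{a})$, where $a$ is a product of $t\ge1$ distinct primes that are $-1$ mod $p$. Each of these primes gives $d=(p-1)/2$ nonsplit primes. So, whether or not $p$ is regular, a generic $k_\infty$ has
$$
\mu=(t-1)(p-1)/2.
$$

\subsection{An exceptional extension} Let $k'$ be imaginary quadratic. Let $F/\mathbb Q$ be a real cyclic extension of degree $p$, ramified at exactly two primes, both inert in $k'$ and different from $p$. Then $k=k'F$ is a CM field and $kk'_\infty/k$ is anticyclotomic. Corollary \ref{Cor}, applied to $k/k'$, shows that this extension has $\mu=1$. On the other hand, Theorem \ref{Main} with $K=k$ gives $\mu=0$ for a generic anticyclotomic $\mathbb Z_p$-extension of $k$. So the exceptional hyperplanes cannot be omitted from our theorems.

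\end{document}
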